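\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=2.7cm]{geometry}

\title{The Master Ward Identity and Noether's theorem\\ for rational vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ox}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\vev}[1]{\langle#1\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
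\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remk}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We prove that every derivation of a simple, rational, $C_2$-cofinite vertex operator
algebra $V$ of CFT type is the zero mode of a field of weight one. Thus every continuous
symmetry of a rational chiral conformal field theory has a Noether current. This answers
a question going back to Dong and Griess. As a consequence, the outer automorphism group
of $V$ is finite, and the full automorphism group is finite if $V_1=0$. For the proof we
formulate a Master Ward Identity (MWI) which involves the symmetry but no current. We show
that it is equivalent to the existence of the current, and we derive it from charge
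conservation on the torus.
\end{abstract}

\section{Introduction}

In a chiral conformal field theory, described by a vertex operator algebra $V$, a current
$J\in V_1$ generates the infinitesimal symmetry $D=J_0$. Its Ward identity is the operator
product expansion
\be\label{eq:OPE}
Y(J,z)\,Y(a,w)\ \sim\ \frac{Y(Da,w)}{z-w}+\sum_{k\geq1}\frac{Y(J_ka,w)}{(z-w)^{k+1}}\,.
\ee
The simple pole is prescribed by the symmetry. The higher poles are contact terms which
tell how $a$ responds to the derivatives of a position dependent symmetry parameter.

Noether's theorem is the converse statement: given $D$, there should be a current. But a
vertex operator algebra has no Lagrangian from which $J$ or the higher poles could be read
off, and the statement is false in general. The triplet algebras are $C_2$-cofinite, have
$V_1=0$, and have the automorphism group $PSL_2(\bC)$ \cite{ALM13}.

Dong and Griess \cite{DG02} proved that the automorphism group of a finitely generated
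vertex operator algebra is algebraic, and raised the question whether all derivations are
inner when $V$ is rational. A conjecture of Huang and Qi \cite{HQ20} on the first
cohomology $H^1(V,W)$ contains the same assertion as its case $W=V$. Positive answers are
known for particular classes, among them lattice theories \cite{DN99}, framed theories with
$V_1=0$ \cite{M04}, affine theories and minimal models \cite{Q22}, and holomorphic theories
with $c=24$ and $V_1\neq0$ \cite{BLS23}. In the operator algebraic setting, the split
property yields local implementers of a symmetry \cite{BDL86}, but not a current. We know
of no earlier proof of the following general statement.

\begin{thm}\label{th:main}
Let $V$ be a simple, rational, $C_2$-cofinite vertex operator algebra of CFT type. Then
every derivation of $V$ is of the form $J_0$ with $J\in V_1$.
\end{thm}

Neither unitarity nor self-duality is assumed.

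The terminology is adapted from the treatment of scalar QED by D\"utsch, Peters and Rehren
\cite{DPR21}. They distinguish a naive Ward identity, which contains only the charge
operator, from the Master Ward Identity (MWI), which has an extra contact term multiplying
the derivative of the symmetry parameter. They remove the anomaly of the MWI by a finite
renormalization, after showing that its integral vanishes by charge conservation. In their
setting the current is known from the outset. Here
we construct the finite renormalization first and obtain the current as its
derivative.

\medskip

The paper is organized as follows. In Sect.~\ref{sec:naive} we make the symmetry position
dependent and exhibit the resulting anomaly.

In Sect.~\ref{sec:MWI} we formulate the MWI. It asks that this anomaly be cancelled by a
finite renormalization of the vacuum functional.

In Sect.~\ref{sec:equiv} we prove that a derivation satisfies the MWI if and only if it is
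inner.

In Sect.~\ref{sec:proof} we prove that every derivation satisfies the MWI. Together with
Sect.~\ref{sec:equiv}, this gives Theorem~\ref{th:main}.

In Sect.~\ref{sec:aut} we draw the consequences for automorphism groups.

\medskip

Three ideas in the proof have precedents. Dong, Li and Mason \cite{DLM00} obtained
twisted modules for automorphisms of finite order from modular transforms of trace
functions. Dong and Mason \cite{DM04} used the failure of modularity of the Eisenstein
series $E_2$ to prove that $V_1$ is reductive. Trace functionals with an insertion of the
Weierstrass $\zeta$-function, attached to self-extensions of modules, occur in the work of
van Ekeren and Heluani on chiral homology \cite{EH24}.

\subsection{Some technical preparations}\label{sec:prep}

We use the conventions of \cite{FHL93}, with $Y(a,w)=\sum_na_nw^{-n-1}$, conformal vector
$\omega$ and central charge $c$. Throughout, $V$ satisfies the hypotheses of
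Theorem~\ref{th:main}. \emph{CFT type} means that $V=\bigoplus_{n\geq0}V_n$ with
$V_0=\bC\vac$. \emph{Rational} means that every admissible ($\mathbb N$-graded) module is
completely reducible. \emph{$C_2$-cofinite} means that the span of the vectors $a_{-2}b$
has finite codimension.

A \emph{derivation} is a linear map $D\colon V\to V$ with
\[
D(a_nb)=(Da)_nb+a_n(Db),\qquad D\omega=0 .
\]
It commutes with all $L_n$. For $J\in V_1$ the zero mode $J_0$ is a derivation, and such
derivations are called \emph{inner}.

We write $\vev{b}$ for the coefficient of $\vac$ in $b\in V$. For a formal Laurent series
$p(w)$ we put
\[
a_p\,b:=\Res_w\,p(w)\,Y(a,w)b .
\]
Translation covariance and the grading give
\be\label{eq:transl}
[L_{-1},a_p]=-a_{p'},\qquad \vev{L_{-1}b}=0 .
\ee
Skew-symmetry, $Y(a,w)b=e^{wL_{-1}}Y(b,-w)a$, gives
\be\label{eq:skew}
\vev{Y(a,-1)b}=\vev{Y(b,1)a},\qquad
b_0\,a=-\sum_{k\geq0}\frac{(-L_{-1})^k}{k!}\,a_kb .
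\ee
We need two spaces of test functions:
\[
\sP_n:=w^{n-2}\,\bC[w^{-1}],\qquad \sO_n:=(1+w)^n\,w^{-2}\,\bC[w^{-1}] .
\]
So $\sP_n$ consists of the Laurent polynomials of degree $\leq n-2$, and $\sO_n$ of those
elements of $\sP_n$ which vanish to order at least $n$ at $w=-1$.

There are finitely many irreducible $V$-modules $M_1=V,M_2,\dots,M_r$, up to isomorphism.
We denote by $M(0)$ the lowest weight space of $M$, by $M'$ its graded dual, and by
$o(a)$ the weight preserving mode of $a$. The proof uses three known results.

\paragraph{(Z1) Zhu's algebra \cite{Z96,DLM98}.}
Let $O(V)$ be the span of all $a_pb$ with $n\geq0$, $a\in V_n$, $p\in\sO_n$, $b\in V$. Then
$A(V)=V/O(V)$ is an associative algebra, and $o$ induces an isomorphism
$A(V)\cong\bigoplus_i\End M_i(0)$. The commutator of the classes of $a\in V_n$ and $b$ is
the class of $a_pb$ with $p=(1+w)^{n-1}$.

\paragraph{(Z2) Modular invariance \cite{Z96,DLM00}.}
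The fields $Y[a,z]:=Y(e^{zL_0}a,e^z-1)$ define a second vertex operator algebra structure
on $V$, with conformal vector $\omega-\frac c{24}\vac$ and grading $V=\bigoplus V_{[k]}$.
The series
\[
Z_M(v,\tau):=\tr_M\,o(v)\,q^{L_0-c/24},\qquad q=e^{2\pi i\tau},
\]
converge to holomorphic functions on the upper half plane. There is a matrix $S$,
independent of $v$ and $k$, such that the vector $Z=(Z_{M_1},\dots,Z_{M_r})$ satisfies
\be\label{eq:modular}
Z(v,-1/\tau)=\tau^k\,S\,Z(v,\tau)\qquad\text{for }v\in V_{[k]} .
\ee

\paragraph{(PW) Li's Peter--Weyl theorem \cite{L02}.}
Let $\sD$ be the space of linear functionals $\psi$ on $V$ with the following property. For
each homogeneous $a$ there is an $N$ such that, for all $b\in V$, the series
$(1+w)^N\psi(Y(a,w)b)$ is a Laurent polynomial of degree $\leq N$. Then the map
\be\label{eq:PW}
\mu\colon\bigoplus_{i=1}^rM_i'\ox M_i\longrightarrow\sD,\qquad
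\mu(m'\ox m)(b):=m'\bigl(Y_{M_i}(b,1)\,m\bigr),
\ee
is a linear bijection. Appendix~\ref{app:PW} translates this from the conventions of
\cite{L02}.

\section{The naive Ward Identity}\label{sec:naive}

Let $a\in V_n$ and let $b$ be homogeneous. By the grading, $\vev{Y(a,w)b}$ is a multiple of
$w^{-n-\wt b}$. Hence
\be\label{eq:vacuum}
\vev{a_pb}=0\qquad\text{for }p\in\sP_n .
\ee
In particular this holds for $p\in\sO_n$. These are the test functions for which the
contour of $a$ can be pulled across the points $w=-1$ and $w=\infty$, even when lowest
weight states are inserted there.

Let $D$ be a derivation. We give it the position dependent parameter
\[
\ell(w):=\log(1+w)=w-\tfrac12w^2+\dots,
\]
which has a constant jump along a cut joining these two points. If only the simple pole in
\eqref{eq:OPE} is taken into account, the transformation replaces $Y(a,w)$ by
$Y(a,w)-\eps\,\ell(w)\,Y(Da,w)$, where $\eps^2=0$, and leaves the vector $b$ at $w=0$
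unchanged. Invariance of \eqref{eq:vacuum} would then mean
\be\label{eq:naive}
\vev{(Da)_{p\ell}\,b}=0\qquad\text{for }a\in V_n,\ p\in\sO_n,\ b\in V .
\ee
We call this the naive Ward identity, and its left hand side the \emph{anomaly}.

The naive identity already fails for nonabelian current algebras. For $a,b\in V_1$ and
$p=(1+w)/w^2$, the anomaly equals $-\frac16\vev{(Da)_1b}$.

\section{The Master Ward Identity}\label{sec:MWI}

To see what is missing in \eqref{eq:naive}, suppose for the moment that $D=J_0$. The
commutator formula reads
\be\label{eq:comm}
[J_\ell,a_p]=(Da)_{p\ell}+\sum_{k\geq1}\frac1{k!}\,(J_ka)_{p\,\ell^{(k)}} .
\ee
For $a\in V_n$ and $p\in\sO_n$, the vector $J_ka$ lies in $V_{n-k}$. If $1\leq k\leq n$,
then $p\,\ell^{(k)}$ is a multiple of $p/(1+w)^k\in\sO_{n-k}$. So the sum in
\eqref{eq:comm} has zero vacuum expectation by \eqref{eq:vacuum}, and so has $a_pJ_\ell b$.
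We are left with $\vev{(Da)_{p\ell}b}=K(a_pb)$, where
\be\label{eq:K-inner}
K(b):=\vev{J_\ell\,b}=\sum_{k\geq1}\frac{\ell^{(k)}(0)}{k!}\,\vev{J_kb} .
\ee
The functional $K$ consists precisely of the contact terms in \eqref{eq:OPE}. They play the
role of the operator $\theta_\mu$ in \cite{DPR21}. Its existence can be postulated without
mentioning a current.

\begin{defn}\label{df:MWI}
A derivation $D$ satisfies the \emph{Master Ward Identity} if there is a linear functional
$K$ on $V$ such that
\be\label{eq:MWI}
K(a_pb)=\vev{(Da)_{p\ell}\,b}\qquad
\text{for all }n\geq0,\ a\in V_n,\ p\in\sO_n,\ b\in V .
\ee
\end{defn}

Equivalently, the renormalized vacuum functional $\vev{\,\cdot\,}+\eps K$ annihilates the
transformed vectors $a_pb-\eps\,(Da)_{p\ell}b$. The condition is not automatic, because
there are many linear relations among the vectors $a_pb$, and the anomaly has to respect
all of them.

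\begin{remk}
For inner $D$, formula \eqref{eq:K-inner} is the first order term of Li's
$\Delta$-operator \cite{L97}, which turns modules into twisted modules. The MWI is an
infinitesimal form of the existence of a twisted vacuum. We shall not need twisted modules.
\end{remk}

\section{Equivalence of the MWI with the existence of a current}\label{sec:equiv}

\begin{thm}\label{th:equiv}
A derivation of $V$ satisfies the MWI if and only if it is inner.
\end{thm}

\begin{proof}
One direction was shown in Sect.~\ref{sec:MWI}. Conversely, let $K$ satisfy
\eqref{eq:MWI}. We shall find the current in the derivative
\[
\psi(b):=K(L_{-1}b).
\]
Fix $a\in V_n$, and measure the violation of \eqref{eq:MWI} on the larger space $\sP_n$ by
\[
\Delta(p,b):=K(a_pb)-\vev{(Da)_{p\ell}\,b},\qquad p\in\sP_n .
\]
Since $\Delta$ vanishes for $p\in\sO_n$, it is a contact term at $w=-1$. That is, there are
linear functionals $\delta_0,\dots,\delta_{n-1}$ on $V$ with
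\be\label{eq:contact}
\Delta(p,b)=\sum_{k=0}^{n-1}p^{(k)}(-1)\,\delta_k(b).
\ee
We put $\delta_k:=0$ for all other integers $k$.

\emph{The derivative of the MWI.} By \eqref{eq:transl},
\[
\psi(a_pb)=K(a_pL_{-1}b)-K(a_{p'}b),
\qquad
\vev{(Da)_{p\ell}L_{-1}b}=\vev{(Da)_{(p\ell)'}\,b}.
\]
The second equation gives
\[
\vev{(Da)_{p\ell}L_{-1}b}-\vev{(Da)_{p'\ell}\,b}
=\Res_{w=0}\frac{p(w)}{1+w}\,\vev{Y(Da,w)b}
=-p(-1)\,\vev{Y(Da,-1)b}.
\]
Here we used the residue theorem: $\vev{Y(Da,w)b}$ is a Laurent polynomial of degree
$\leq-n$, so the integrand is $O(w^{-3})$ at infinity. With \eqref{eq:skew} we obtain
\be\label{eq:dMWI}
\psi(a_pb)=\Delta(p,L_{-1}b)-\Delta(p',b)-p(-1)\,\vev{Y(b,1)Da}
\qquad\text{for }p\in\sP_n .
\ee

\emph{$\psi$ is a matrix coefficient.} Take $p=(1+w)^{n+1}w^{-j}$ with $j\geq3$. Then $p$
and $p'$ lie in $\sO_n$ and $p(-1)=0$, so $\psi(a_pb)=0$ by \eqref{eq:dMWI}. This says that
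$(1+w)^{n+1}\psi(Y(a,w)b)$ is a Laurent polynomial of degree $\leq1$, for every $b$. As $a$
was an arbitrary homogeneous vector, $\psi\in\sD$. By (PW) there is a
$\Psi\in\bigoplus_iM_i'\ox M_i$ with $\psi=\mu(\Psi)$. It does not depend on $a$.

By duality \cite{FHL93}, $\mu(m'\ox m)(Y(a,w)b)$ is the expansion at $w=0$ of a rational
function with poles at most at $0,-1,\infty$. Its expansion at $w=-1$ is
$m'(Y(b,1)Y(a,1+w)m)$, and the order of its pole at infinity has a bound independent of
$b$. For all $p\in\sP_n$ of sufficiently low degree, the residue theorem therefore gives
\be\label{eq:residue}
\psi(a_pb)=-\sum_{k\geq0}\frac{p^{(k)}(-1)}{k!}\;\mu\bigl((1\ox a_k)\Psi\bigr)(b).
\ee
The sum is finite. Laurent polynomials of arbitrarily low degree still have arbitrary
finite jets at $w=-1$. So we may compare the coefficients of $p^{(k)}(-1)$ in
\eqref{eq:contact}, \eqref{eq:dMWI} and \eqref{eq:residue}. Writing $\vac'\in V'$ for the
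functional $\vev{\,\cdot\,}$, we find
\be\label{eq:descent}
\frac1{k!}\,\mu\bigl((1\ox a_k)\Psi\bigr)=\delta_{k-1}-\delta_k\circ L_{-1}
+\begin{cases}\mu(\vac'\ox Da)&\text{for }k=0,\\ 0&\text{for }k\geq1.\end{cases}
\ee

\emph{Elimination of the contact terms.} Compose \eqref{eq:descent} with $L_{-1}^k$ and sum
over $k\geq0$. The terms containing the $\delta_k$ cancel in pairs. Moreover
$Y(L_{-1}b,1)=[L_{-1},Y(b,1)]$, so $\mu(\Phi)\circ L_{-1}=\mu(\Lambda\Phi)$ for all $\Phi$,
where
\[
\Lambda(m'\ox m):=(m'\circ L_{-1})\ox m-m'\ox L_{-1}m .
\]
Since $\mu$ is injective, we arrive at
\be\label{eq:tensor}
\vac'\ox Da=\sum_{k\geq0}\frac1{k!}\,\Lambda^k(1\ox a_k)\Psi .
\ee
Define $\pi\colon\bigoplus_iM_i'\ox M_i\to V$ by $\pi(m'\ox m):=m'(\vac)\,m$ on the summand
$V'\ox V$, and by zero on the other summands. Then $\pi\circ(1\ox a_k)=a_k\circ\pi$. Also
$\pi\circ\Lambda=-L_{-1}\circ\pi$, because $L_{-1}\vac=0$. Put $u:=-\pi(\Psi)$. Applying
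$\pi$ to \eqref{eq:tensor} and using \eqref{eq:skew}, we get
\[
Da=-\sum_{k\geq0}\frac{(-L_{-1})^k}{k!}\,a_ku=u_0\,a .
\]
This holds for all homogeneous $a$, with the same $u$. Since $D$ preserves weights,
$D=J_0$, where $J$ is the component of $u$ in $V_1$.
\end{proof}

\section{Proof of the Master Ward Identity}\label{sec:proof}

\begin{thm}\label{th:MWI}
Every derivation $D$ of $V$ satisfies the MWI.
\end{thm}

We first outline the argument. The sphere with $w=-1$ and $w=\infty$ identified is a
degenerate torus, and the cut of $\ell$ is the cycle passing through the node. On a smooth
torus, a cut along the \emph{other} cycle causes no difficulty: it is produced by inserting
the conserved charge into a trace (Steps 1 and 2). The modular transformation
$\tau\mapsto-1/\tau$ exchanges the two cycles (Step 3). Finally we let the torus degenerate,
and check that no new linear relations appear in the limit (Step 4).

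We need some notation for elliptic functions. Let $B_k$ be the Bernoulli numbers, and for
even $k\geq2$ let
\[
E_k(\tau):=-\frac{B_k}{k!}+\frac2{(k-1)!}\sum_{n\geq1}\sum_{j|n}j^{k-1}q^n .
\]
For $k\geq4$ these belong to the ring of modular forms $\sM:=\bC[E_4,E_6]$, whereas
\be\label{eq:E2}
E_2(-1/\tau)=\tau^2E_2(\tau)-\frac{\tau}{2\pi i}\,.
\ee
The Weierstrass functions of the lattice $2\pi i(\bZ+\tau\bZ)$ are
$\zeta(z)=z^{-1}-\sum_{k\geq4}E_kz^{k-1}$, with $k$ even, and $\wp=-\zeta'$. We put
$x:=e^z$ and
\be\label{eq:P}
P:=\zeta(z)-E_2\,z=\frac{x+1}{2(x-1)}-\sum_{n\geq1}\sum_{j|n}(x^j-x^{-j})\,q^n .
\ee
As a function of $x$, it satisfies $P(qx)=P(x)-1$. Let $\sE$ be the $\sM$-module spanned by
the elliptic functions $1,\wp,\wp',\wp'',\dots$. For a Laurent series $f(z)$ we write
\[
a[f]\,b:=\Res_z\,f(z)\,Y[a,z]\,b .
\]
For $a\in V_n$, the substitution $w=e^z-1$, that is $z=\ell(w)$, gives
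\be\label{eq:subst}
a[f]\,b=a_pb\qquad\text{with}\quad p(w)=(1+w)^{n-1}f(\ell(w)).
\ee
We extend the traces $Z_M$ linearly over $\sM$.

\medskip\noindent\textbf{Step 1}: \emph{On each irreducible module $M$ there is a charge
operator $Q$ with}
\be\label{eq:charge}
[Q,Y_M(a,w)]=Y_M(Da,w),\qquad[Q,L_0]=0 .
\ee
The map $a\mapsto a+\eps Da$ is a homomorphism $V\to V\oplus\eps V$ which fixes $\omega$.
Hence the fields $Y_M(a+\eps Da,w)$ make $M\oplus\eps M$ a graded $V$-module, with submodule
$\eps M$ and quotient $M$. By rationality the quotient map has a $V$-linear section
$m\mapsto m+\eps Qm$. Its $V$-linearity is the first equation in \eqref{eq:charge}. The
second follows by taking $a=\omega$.

\medskip\noindent\textbf{Step 2}: \emph{For $a,b\in V$ and $f\in\sE$ we have}
\be\label{eq:torus}
Z_M(a[f]b)=0,\qquad
\tr_MQ\,o(a[f]b)\,q^{L_0-c/24}=Z_M\bigl((Da)[fP]\,b\bigr)
\ee
\emph{as formal series in $q$.} The first identity is due to Zhu \cite{Z96}. We derive both
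at once.

For homogeneous $a$, let $a(m):=a_{\wt a-1+m}$ be the mode which lowers the weight by $m$,
and extend this notation linearly. Let $g$ be a rational function of $x=e^z$ with poles at
most at $0,1,\infty$. Denote its expansions for $|x|>1$ and $|x|<1$ by $\sum_mg_m^+x^m$ and
$\sum_mg^-_mx^m$, respectively. The weight preserving part of the Jacobi identity is
\be\label{eq:Jacobi}
o(a[g]b)=\sum_{m\in\bZ}\bigl(g_m^+\,a(m)\,b(-m)-g_m^-\,b(-m)\,a(m)\bigr).
\ee
By \eqref{eq:P}, the functions $g=f$ and $g=fP$ are power series in $q$ whose coefficients
are rational functions of this kind. We apply \eqref{eq:Jacobi} to them order by order. The
series $g_m^\pm\in\bC[[q]]$ are then the Laurent coefficients of $g$ on the annuli
$1<|x|<|q|^{-1}$ and $|q|<|x|<1$. From $f(qx)=f(x)$ and $P(qx)=P(x)-1$ we read off
\be\label{eq:jumps}
f_m^+-q^mf_m^-=0,\qquad (fP)^+_m-q^m(fP)^-_m=f_m^+ .
\ee

Let $C$ be an operator on $M$ commuting with $L_0$, and abbreviate
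$\mathrm{T}(X):=\tr_MX\,q^{L_0-c/24}$. Since $q^{L_0}a(m)=q^{-m}a(m)\,q^{L_0}$, cyclicity of
the trace on the finite dimensional weight spaces gives
\[
\mathrm{T}\bigl(C\,b(-m)\,a(m)\bigr)
=q^m\,\mathrm{T}\bigl(C\,a(m)\,b(-m)\bigr)-q^m\,\mathrm{T}\bigl([C,a(m)]\,b(-m)\bigr).
\]
Inserting this into \eqref{eq:Jacobi}, we obtain
\be\label{eq:cyclic}
\mathrm{T}\bigl(C\,o(a[g]b)\bigr)
=\sum_m(g_m^+-q^mg_m^-)\,\mathrm{T}\bigl(C\,a(m)\,b(-m)\bigr)
+\sum_mq^mg_m^-\,\mathrm{T}\bigl([C,a(m)]\,b(-m)\bigr).
\ee
Each order in $q$ receives only finitely many terms. Indeed, $g_m^+\to0$ for $m\to+\infty$
and $g_m^-\to0$ for $m\to-\infty$ in the $q$-adic sense. Moreover, for $m<0$ the traces
begin at least $|m|$ orders above the lowest weight, because $b(-m)$ annihilates the first
$|m|$ weight spaces.

Now use \eqref{eq:jumps}. For $C=1$ and $g=f$, \eqref{eq:cyclic} is the first identity in
\eqref{eq:torus}. For $C=Q$ and $g=f$, its right hand side equals
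\[
\sum_mf_m^+\,\mathrm{T}\bigl((Da)(m)\,b(-m)\bigr)
\]
by \eqref{eq:charge}. The same expression results for $C=1$ and $g=fP$, with $a$ replaced by
$Da$. This proves the second identity.

\medskip\noindent\textbf{Step 3}: Let $\sC:=V\ox V\ox\sE$. We define three $\sM$-linear maps
$\sC\to V\ox\sM$ by
\[
d(a\ox b\ox f):=a[f]b,\qquad
\sigma(a\ox b\ox f):=(Da)[zf]b,\qquad
\eta(a\ox b\ox f):=(Da)[\zeta f]b .
\]
The kernel of $d$ consists of the linear relations among the vectors $a[f]b$, and $\sigma$
is the anomaly on the torus. We claim that \emph{the anomaly vanishes on all relations}:
\be\label{eq:noanomaly}
Z_M(\sigma\rho)=0\qquad\text{for all }\rho\in\ker d\text{ and all irreducible }M .
\ee

Assign the degree $k$ to $V_{[k]}$ and to $E_k$, and the degree $-1$ to $z$. Then $\zeta$ and
$\wp^{(j)}$ have degrees $1$ and $j+2$. The derivation $D$ has degree $0$, because it
commutes with all $L_n$. So $d$, $\sigma$ and $\eta$ are homogeneous of degrees $-1$, $-2$
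and $0$, and it suffices to treat homogeneous $\rho\in\ker d$. Let $\sigma\rho$ have degree
$k$, so that $\eta\rho$ has degree $k+2$.

Apply the second identity in \eqref{eq:torus} to $\rho$. Its left hand side is zero, since
$d\rho=0$. As $P=\zeta-E_2z$, we obtain, for all irreducible modules simultaneously,
\be\label{eq:quasi}
Z(\eta\rho,\tau)=E_2(\tau)\,Z(\sigma\rho,\tau).
\ee
The charge operators no longer occur in this equation. By (Z2), it is therefore an identity
of holomorphic functions. The law \eqref{eq:modular} extends to all elements of degree $k$
in $V\ox\sM$. Replacing $\tau$ by $-1/\tau$ in \eqref{eq:quasi} and using \eqref{eq:E2}, we
get
\[
\tau^{k+2}\,S\,Z(\eta\rho,\tau)
=\Bigl(\tau^2E_2(\tau)-\frac\tau{2\pi i}\Bigr)\,\tau^k\,S\,Z(\sigma\rho,\tau).
\]
Comparison with \eqref{eq:quasi} leaves $S\,Z(\sigma\rho,\tau)=0$. By \eqref{eq:modular},
$Z(\sigma\rho,-1/\tau)=0$ for all $\tau$. This proves \eqref{eq:noanomaly}.

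\medskip\noindent\textbf{Step 4}: We pass to $q=0$. Let $\fm\subset\sM$ be the maximal ideal
of elements whose $q$-expansion has no constant term. At $q=0$ we have
$\wp=x/(x-1)^2+\frac1{12}$. Hence $\sE$ reduces to
\[
\sE_0=\operatorname{span}\bigl\{\,1,\ x/(x-1)^j\ (j\geq2)\,\bigr\}.
\]
Let $d_0,\sigma_0\colon V\ox V\ox\sE_0\to V$ be the reductions of $d$ and $\sigma$. For
$a\in V_n$, formula \eqref{eq:subst} turns $f=x/(x-1)^j$ into $p=(1+w)^nw^{-j}$, and these
functions span $\sO_n$. It turns $f=1$ into $p=(1+w)^{n-1}$. By (Z1),
\be\label{eq:fibre}
V/\im d_0=A(V)/[A(V),A(V)] .
\ee
This space has dimension $r$, and the traces over the $M_i(0)$ form a basis of its dual.
Choose $b_1,\dots,b_r\in V$ with $\tr_{M_i(0)}o(b_j)=\delta_{ij}$.

\emph{The module $\sH:=(V\ox\sM)/\im d$ is free after localization at $\fm$.} For
homogeneous $a,b$, the element $a[\wp]b$ equals $a_{-2}b$ plus an $\sM$-linear combination
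of vectors of lower $L_0$-weight. Induction on the weight shows that $\sH$ is generated by a
graded complement of $\operatorname{span}\{a_{-2}b\}$, which is finite dimensional. Since
$\sH/\fm\sH$ is the space \eqref{eq:fibre}, Nakayama's lemma shows that $b_1,\dots,b_r$
generate the localization $\sH_\fm$.

To see that they are independent, suppose that $\sum_jm_jb_j\in\im d$ with $m_j\in\sM$. By
\eqref{eq:torus}, $\sum_jm_jZ_{M_i}(b_j)=0$ for all $i$. If $h_i$ is the lowest weight of
$M_i$, then
\[
q^{c/24-h_i}\,Z_{M_i}(b_j)=\delta_{ij}+O(q)
\]
is an invertible matrix over $\bC[[q]]$. So all $m_j$ have vanishing $q$-expansion. Since
$E_4$ and $E_6$ are algebraically independent as $q$-series, all $m_j$ are zero. Thus
$\sH_\fm$ is free.

\emph{Every relation at $q=0$ lifts.} Let $\rho_0\in\ker d_0$, and let $\rho_1\in\sC$ reduce
to $\rho_0$. Then $d\rho_1\in\im d\,\cap\,\fm(V\ox\sM)$. Because $\sH_\fm$ is free,
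$(\im d)_\fm$ is a direct summand of $(V\ox\sM)_\fm$. Therefore $d\rho_1\in\fm(\im d)_\fm$.
Clearing denominators, we find $s\in\sM$ with constant term $1$, and $\rho_2\in\fm\,\sC$,
such that
\[
\rho:=s\rho_1-\rho_2\in\ker d .
\]
This relation also reduces to $\rho_0$.

\emph{Conclusion.} By \eqref{eq:noanomaly}, $Z_V(\sigma\rho)=0$. The coefficient of
$q^{-c/24}$ in this series is $\tr_{V_0}o(\sigma_0\rho_0)=\vev{\sigma_0\rho_0}$. So the
functional $\vev{\sigma_0(\,\cdot\,)}$ vanishes on $\ker d_0$, and
\[
K(d_0\xi):=\vev{\sigma_0\xi},\qquad\xi\in V\ox V\ox\sE_0,
\]
is well defined on $\im d_0$. Extend it linearly to $V$. Then
$K(a[f]b)=\vev{(Da)[zf]b}$ for all $f\in\sE_0$. By \eqref{eq:subst}, the choices
$f=x/(x-1)^j$ with $j\geq2$ give \eqref{eq:MWI}. \hfill$\qed$

\medskip

Theorems~\ref{th:equiv} and~\ref{th:MWI} together prove Theorem~\ref{th:main}.

\section{Consequences for the automorphism group}\label{sec:aut}

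Let $\Aut(V)$ be the group of automorphisms of $V$ fixing $\omega$. Let $\Inn(V)$ be the
normal subgroup generated by the operators $e^{J_0}$ with $J\in V_1$.

\begin{cor}\label{co:aut}
Let $V$ be as in Theorem~\ref{th:main}.
\begin{enumerate}
\item[\textup{(a)}] $\Inn(V)$ is the identity component of $\Aut(V)$, and
$\Aut(V)/\Inn(V)$ is finite.
\item[\textup{(b)}] If $V_1=0$, then $\Aut(V)$ is finite.
\item[\textup{(c)}] If $V$ is self-dual, the Lie algebra of $\Aut(V)$ is reductive.
\end{enumerate}
\end{cor}

\begin{proof}
Being $C_2$-cofinite and of CFT type, $V$ is finitely generated \cite{GN03}. By
\cite{DG02}, $\Aut(V)$ is then a linear algebraic group whose Lie algebra is the algebra of
derivations. By Theorem~\ref{th:main}, this Lie algebra is $\{J_0\mid J\in V_1\}$. An
algebraic group has finitely many components, and its identity component is generated by
exponentials. This gives (a) and (b). For self-dual $V$ the Lie algebra $V_1$ is reductive
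\cite{DM04}, and so is every quotient of it. This gives (c).
\end{proof}

For example, every holomorphic $C_2$-cofinite vertex operator algebra of CFT type with
$V_1=0$ has a finite automorphism group, whatever its central charge. No frame or other
explicit construction is needed.

\begin{remk}[The first cohomology]
In \cite{HQ20,Q22}, derivations are required to preserve the grading, but not to annihilate
$\omega$. For self-dual $V$ this makes no difference. Let $D$ be such a derivation and put
$t:=D\omega$. Then $t_1=[D,L_0]=0$, and skew-symmetry gives
$0=t_1\omega=2t-L_{-1}L_1t$. So $t=L_{-1}u$ with $u\in V_1$. Self-duality implies
$L_1V_1=0$. Hence, for every $v\in V_1$,
\[
0=D(L_1v)=t_2v+L_1Dv=-2\,u_1v .
\]
The form $\vev{u_1v}$ on $V_1$ is nondegenerate, so $u=0$. Thus Theorem~\ref{th:main} proves
the case $W=V$ of the conjecture of Huang and Qi for all strongly rational $V$. Derivations
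with values in other modules $W$ are not covered by our argument.
\end{remk}

\begin{remk}[Fermionic theories]
Let $U=V\oplus M$ be a vertex operator superalgebra whose even part $V$ is as in
Theorem~\ref{th:main}. Suppose that the odd part $M$ is an irreducible $V$-module and that
not all products of odd vectors vanish. Then every even derivation $D$ of $U$ with
$D\omega=0$ is inner. Indeed, after subtracting a zero mode $J_0$, we may assume $D|_V=0$.
By Schur's lemma, $D$ acts on $M$ as a scalar $\lambda$. For $m,m'\in M$ we get
$0=D(m_nm')=2\lambda\,m_nm'$, so $\lambda=0$.
\end{remk}

\appendix

\section{The conventions in the Peter--Weyl theorem}\label{app:PW}

Li \cite{L02} works with the opposite vertex operators
$Y^o(a,y)=Y(e^{yL_1}(-y^{-2})^{L_0}a,y^{-1})$. His space $\sD_{P(-1)}(V)$ consists of the
functionals $\psi$ on $V$ for which every $\psi(Y^o(a,y)b)$ is the expansion at $y=\infty$ of
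a rational function with finite poles at most at $0$ and $-1$, of orders bounded
independently of $b$. Under $w=1/y$ this is the space $\sD$ of Sect.~\ref{sec:prep}. Li
proves the following two statements.
\begin{enumerate}
\item[(1)] Re-expansion of these rational functions at the two poles makes $\sD$ a weak
$V\ox V$-module.
\item[(2)] For $V$-modules $M,N$, the space $\Hom_{V\ox V}(N\ox M,\sD)$ is isomorphic to the
space of intertwining operators of type $\binom{V'}{N\ M}$.
\end{enumerate}

Under our hypotheses every weak $V$-module is a direct sum of irreducible ordinary modules
\cite{ABD04}, and the same holds for $V\ox V$ \cite{DLM97}. The irreducible modules of
$V\ox V$ are the tensor products $N\ox M$ of irreducible $V$-modules \cite{FHL93}. By (2) and
the symmetries of fusion rules \cite{FHL93}, the multiplicity of $N\ox M$ in $\sD$ is
$\dim\Hom_V(N,M')$. Hence $\sD\cong\bigoplus_iM_i'\ox M_i$.

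For a matrix coefficient $\mu(m'\ox m)$, re-expansion at the two poles gives the actions of
$V$ on $m$ and on $m'$, in the local coordinates $1+w$ and $(1+w)^{-1}$. Li's coordinates at
these points differ from them by M\"obius transformations fixing the origin, which act by
invertible operators on $M_i$ and $M_i'$. Up to these operators, the restriction of $\mu$ to
$M_i'\ox M_i$ is thus a module homomorphism. It is nonzero, as one sees by evaluating at
$b=\vac$. So it is an isomorphism onto the $i$-th summand of $\sD$, which is the statement
(PW).

\begin{thebibliography}{99}\itemsep0mm

\bibitem{ABD04} T.~Abe, G.~Buhl and C.~Dong,
``Rationality, regularity, and $C_2$-cofiniteness'',
Trans. Amer. Math. Soc. \textbf{356} (2004), 3391--3402.

\bibitem{ALM13} D.~Adamovi\'c, X.~Lin and A.~Milas,
``ADE subalgebras of the triplet vertex algebra $\mathcal W(p)$: $A$-series'',
Commun. Contemp. Math. \textbf{15} (2013), 1350028.

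\bibitem{BLS23} K.~Betsumiya, C.H.~Lam and H.~Shimakura,
``Automorphism groups and uniqueness of holomorphic vertex operator algebras of central
charge 24'', Commun. Math. Phys. \textbf{399} (2023), 1773--1810.

\bibitem{BDL86} D.~Buchholz, S.~Doplicher and R.~Longo,
``On Noether's theorem in quantum field theory'',
Ann. Phys. \textbf{170} (1986), 1--17.

\bibitem{DG02} C.~Dong and R.L.~Griess,
``Automorphism groups and derivation algebras of finitely generated vertex operator
algebras'', Michigan Math. J. \textbf{50} (2002), 227--239.

\bibitem{DLM97} C.~Dong, H.~Li and G.~Mason,
``Regularity of rational vertex operator algebras'',
Adv. Math. \textbf{132} (1997), 148--166.

\bibitem{DLM98} C.~Dong, H.~Li and G.~Mason,
``Twisted representations of vertex operator algebras'',
Math. Ann. \textbf{310} (1998), 571--600.

\bibitem{DLM00} C.~Dong, H.~Li and G.~Mason,
``Modular-invariance of trace functions in orbifold theory and generalized Moonshine'',
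Commun. Math. Phys. \textbf{214} (2000), 1--56.

\bibitem{DM04} C.~Dong and G.~Mason,
``Rational vertex operator algebras and the effective central charge'',
Int. Math. Res. Not. (2004), 2989--3008.

\bibitem{DN99} C.~Dong and K.~Nagatomo,
``Automorphism groups and twisted modules for lattice vertex operator algebras'',
Contemp. Math. \textbf{248} (1999), 117--133.

\bibitem{DPR21} M.~D\"utsch, L.~Peters and K.-H.~Rehren,
``The Master Ward Identity for scalar QED'',
Ann. Henri Poincar\'e \textbf{22} (2021), 2893--2933.

\bibitem{EH24} J.~van Ekeren and R.~Heluani,
``The first chiral homology group'',
Commun. Math. Phys. \textbf{405} (2024).

\bibitem{FHL93} I.B.~Frenkel, Y.-Z.~Huang and J.~Lepowsky,
``On axiomatic approaches to vertex operator algebras and modules'',
Mem. Amer. Math. Soc. \textbf{104} (1993), no.~494.

\bibitem{GN03} M.R.~Gaberdiel and A.~Neitzke,
``Rationality, quasirationality and finite $W$-algebras'',
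Commun. Math. Phys. \textbf{238} (2003), 305--331.

\bibitem{HQ20} Y.-Z.~Huang and F.~Qi,
``The first cohomology, derivations and the reductivity of a (meromorphic open-string)
vertex algebra'', Trans. Amer. Math. Soc. \textbf{373} (2020), 7817--7868.

\bibitem{L97} H.~Li,
``The physics superselection principle in vertex operator algebra theory'',
J. Algebra \textbf{196} (1997), 436--457.

\bibitem{L02} H.~Li,
``Regular representations of vertex operator algebras'',
Commun. Contemp. Math. \textbf{4} (2002), 639--683.

\bibitem{M04} M.~Miyamoto,
``A new construction of the moonshine vertex operator algebra over the real number
field'', Ann. Math. \textbf{159} (2004), 535--596.

\bibitem{Q22} F.~Qi,
``First cohomologies of affine, Virasoro and lattice vertex operator algebras'',
Lett. Math. Phys. \textbf{112} (2022).

\bibitem{Z96} Y.~Zhu,
``Modular invariance of characters of vertex operator algebras'',
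J. Amer. Math. Soc. \textbf{9} (1996), 237--302.

\end{thebibliography}
\end{document}
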